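# Sandwiching random graphs with specified degrees between multiplicative random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the uniform random graph with a specified degree sequence. Its edges are dependent, and it is often replaced by a multiplicative (Chung–Lu) model with independent edges. We prove that, with probability tending to one, it contains one such model and is contained in another with asymptotically the same edge probabilities. We require only that the minimum degree is of larger order than $\log n$ and that the $\Delta$ largest degrees carry a vanishing share of the total, where $\Delta$ is the maximum degree. This extends the Kim–Vu sandwich conjecture from regular graphs to sparse irregular degree sequences, including heavy-tailed ones. The upper containment is obtained from a worm sampler whose proposals form a multiplicative graph. The argument also gives a short proof of the regular case for degrees $o(n)$.

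## 1. Introduction

Observed networks usually have very unequal degrees, and a feature of a network is of interest only if the degrees do not already explain it. The standard null model is therefore $G(d)$, a graph drawn uniformly from all simple graphs with degree sequence $d$. Dependence among its edges makes this model hard to analyze. In this article, we show that it can be trapped between two nearly identical graphs with independent edges. For regular graphs, this is the sandwich conjecture of Kim and Vu (2004), proved by Behague, Il'kovič and Montgomery (2025). For sequences that are far from regular, to our knowledge only the lower containment was known.

Our starting point is the device that Tan, Jasra, De Iorio and Ebbels (2016) use to construct priors for Gaussian graphical models. Each node receives a connectivity $\pi_i$, and edges appear independently with probability
$$p_{ij}=\pi_i\pi_j .$$
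They then reach a difficult distribution on graphs through intermediate distributions and Markov moves that preserve the target. Our coupling has a similar outline. A sequence of intermediate distributions accounts for almost all edges of $G(d)$. The remaining edges are resampled by a Markov chain that makes proposals from node $i$, and directs proposals to node $j$, at rates proportional to their degrees. The proposals thus have the product form, although the output has exactly the required degrees.

Section 2 reviews earlier work, and Section 3 states the main theorem. Section 4 describes the intermediate distributions and Section 5 the sampler. Section 6 proves the theorem and gives applications, and Section 7 concludes. Properties P1–P7 are proved in the Supplement that follows.

## 2. Background

Kim and Vu (2004) conjectured that a random $d$-regular graph with $d\gg\log n$ lies between two Erdős–Rényi graphs with edge probabilities $(1\pm o(1))d/n$. They proved the lower containment for $d\ll n^{1/3}/\log^2 n$, and Dudek, Frieze, Ruciński and Šileikis (2017) extended it to $d=o(n)$. These proofs expose the edges in random order. They lose control of the last few edges, which matters only for the upper containment.

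Gao, Isaev and McKay (2020, 2022) obtained both containments for $d\gg\log^4 n$, and also treated nearly regular sequences. Behague et al. (2025) settled the regular case for all $d\gg\log n$.

Gao and Ohapkin (2023a) took up the corresponding question for general sequences. They embed an independent-edge graph in $G(d)$. Its edge probabilities are asymptotically optimal when the squared maximum degree is small compared with the degree sum. When there are larger hubs, they are optimal for most pairs. We obtain the upper containment, together with a lower containment that is optimal for all pairs in the presence of hubs.

Several of our tools are borrowed. Property P1 is a switching estimate of the kind developed by McKay (1981) and Gao and Ohapkin (2023b). Section 4 is a continuous-time form of the exposure argument just described. The sampler is a variant of the matching chain of Broder (1986) and Jerrum and Sinclair (1989), with a single moving defect as in the worm algorithm of Prokof'ev and Svistunov (2001). Storing its randomness in stacks follows Diaconis and Fulton (1991) and Wilson (1996). The new ingredient is the use of this sampler in Section 5 to cover the last edges.

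## 3. Multiplicative model

Let $V=\{1,\dots,n\}$ with $n\ge2$, and let $d=(d_1,\dots,d_n)$ be the degree sequence of some simple graph on $V$. Write $\delta$ and $\Delta$ for its smallest and largest entries, $M=\sum_i d_i$, and $J$ for the sum of its $\Delta$ largest entries. Let
$$\pi_i=\frac{d_i}{\sqrt M},\qquad \lambda_{ij}=\pi_i\pi_j,\qquad p_{ij}=\frac{\lambda_{ij}}{1+\lambda_{ij}} .$$
The product $\pi_i\pi_j$ gives the odds of an edge, as in Britton, Deijfen and Martin-Löf (2006). This keeps $p_{ij}<1$ when $i$ and $j$ are both hubs.

For an array $q=(q_{ij})$, let $B(q)$ be the graph in which each edge $ij$ is present independently with probability $\min\{q_{ij},1\}$. We identify graphs with their edge sets. The closed neighbourhood of $v$ in a graph $H$ is $\Gamma_H[v]$, and $r(S)=\sum_{i\in S}r_i$ for a vector $r$. Logarithms are natural and all implicit constants are absolute.

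### 3.1. Sandwich property

**Theorem 1.** *There are absolute constants $K_0$ and $C$ such that the following holds. Let $K\ge K_0$ be an integer, and suppose that*
$$\delta\ge K^{17}\log n\qquad\text{and}\qquad J\le K^{-4}M .$$
*Then there is a coupling of $G^-\sim B((1-1/K)p)$, $G\sim G(d)$ and $G^+\sim B((1+1/K)p)$ such that*
$$\mathrm P(G^-\subseteq G\subseteq G^+)\ge 1-C/K .$$

If $\delta/\log n\to\infty$ and $J=o(M)$, we may let $K\to\infty$. Both containments then hold with probability $1-o(1)$, for edge probabilities $(1\pm o(1))p_{ij}$.

Since $J\le\Delta^2$, the condition $J=o(M)$ holds whenever $\Delta^2=o(M)$. In that case $p_{ij}$ may be replaced by $\pi_i\pi_j$, which is exactly the multiplicative model. This includes regular graphs of any degree $o(n)$.

The theorem also allows heavy tails. Suppose that $d_i$ is of order $(n/i)^{\alpha}\log^2 n$ for a fixed $0<\alpha<1$. Then $J/M$ is of order $(\Delta/n)^{1-\alpha}\to0$, although $\Delta^2\gg M$ when $\alpha\ge1/2$.

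Neither assumption can simply be dropped. For regular graphs of degree $O(\log n)$, the graph $B((1+o(1))p)$ has nodes of too small a degree. For the second assumption, give $s\approx\log^2n$ nodes degree $n-1$ and the others degree $s+1$, with $n-s$ even. The low-degree nodes then induce a uniform perfect matching. The upper containment fails even if $p$ is replaced by the exact edge probabilities, because the independent-edge graph induced on these nodes has isolated nodes.

## 4. Intermediate distributions

For a vector $r$ and a graph $F$, let $\mathcal G(r,F)$ be the set of simple graphs with degrees $r$ that share no edge with $F$. Write $N=r(V)$.

**P1:** Suppose that $\mathcal G(r,F)\neq\emptyset$, $N>0$ and $\xi\le1/12$. Suppose also that $r(\Gamma_{H\cup F}[v])\le\xi N$ for all $H\in\mathcal G(r,F)$ and all $v$. If $H$ is uniform on $\mathcal G(r,F)$, $u\ne v$ and $uv\notin F$, then
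$$(1-4\xi)\frac{r_ur_v}{N}\le\frac{\mathrm P(uv\in H)}{\mathrm P(uv\notin H)}\le(1+4\xi)\frac{r_ur_v}{N}.$$

Give the edges of $G\sim G(d)$ independent uniform labels in $[0,1]$. Let $G_t$ consist of the edges with label at most $t$, and let $r_i(t)=d_i-\deg_{G_t}(i)$. Given the history up to time $t$, the graph $G\setminus G_t$ is uniform on $\mathcal G(r(t),G_t)$. By P1, these intermediate distributions have approximately multiplicative odds. We stop at time $1-\eta$, and set
$$\eta=K^{-4},\qquad \gamma=K^{-3}.$$

**P2:** Under the assumptions of Theorem 1, $G_{1-\eta}$ can be coupled with independent-edge graphs $B^-$ and $B^+$, whose edge probabilities are respectively at least $(1-2\gamma)p_{ij}$ and at most $(1+\gamma)p_{ij}$, so that with probability at least $1-1/K$,
$$B^-\subseteq G_{1-\eta}\subseteq B^+\qquad\text{and}\qquad |r_i(1-\eta)-\eta d_i|\le\eta^2d_i\ \text{ for all } i. \tag{4.1}$$

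Only about a fraction $\eta$ of the edges remains. We can therefore afford to cover these edges with a multiplicative graph that is $O(K^2)$ times too dense.

## 5. Worm sampler

Throughout this section, $K\ge K_0$, $\xi=K^{-3}$ and $\mathcal G(r,F)\ne\emptyset$. We assume that, for some integer $D$,
$$\deg_F(i)\le D,\qquad K\log n\le r_i\le D/K^3,\qquad r(S)\le\xi N\ \text{ whenever } |S|\le4D. \tag{5.1}$$

### 5.1. Proposed algorithm

Give node $i$ a set $X_i$ of $r_i$ half-edges. Let $X=\bigcup_iX_i$, and let $v(x)$ be the node of $x\in X$. A pair $\{x,y\}$ *projects* to $v(x)v(y)$. A matching $\nu$ on $X$ is *admissible* if its projection $\bar\nu$ has no loops, no repeated edges and no edges of $F$. We write $\nu(x)$ for the partner of $x$.

Let $\Omega_0$ be the set of admissible perfect matchings. Every member of $\mathcal G(r,F)$ is the projection of exactly $\prod_ir_i!$ of them. Let $\Omega_2$ be the set of triples $(\nu,a,b)$, where $\nu$ is admissible and covers all of $X$ except two distinct half-edges, the *head* $a$ and the *tail* $b$.

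> **Algorithm 1.** Start from a uniform $\mu_0\in\Omega_0$. At each step, pick $h\in X$ uniformly.
>
> - From $\mu\in\Omega_0$, delete the pair $\{h,\mu(h)\}$. The head is $\mu(h)$ and the tail is $h$.
> - From $(\nu,a,b)\in\Omega_2$, call $h$ *blocked* if $v(h)\in\Gamma_{\bar\nu\cup F}[v(a)]$.
>   - If $h$ is blocked, stay put.
>   - If $h=b$ is not blocked, add $\{a,b\}$ and so return to $\Omega_0$.
>   - Otherwise, replace $\{h,\nu(h)\}$ by $\{a,h\}$. The new head is $\nu(h)$.
>
> Let $\tau$ be the time of the $K$th return to $\Omega_0$, and output $H=\bar\mu_\tau$.

We generate the picks in a particular way. Each node $i$ has a *stack* $h_{i,1},h_{i,2},\dots$ of independent uniform elements of $X$. When the head lies in $X_i$, the pick is the next unused entry of stack $i$. Picks made from $\Omega_0$ use separate randomness. The stacks are mutually independent and independent of $\mu_0$. Let $L_i$ be the number of entries of stack $i$ used by time $\tau$.

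**P3:** The output $H$ is uniform on $\mathcal G(r,F)$, and $\mathrm P(20N<\tau\le K^2N)\ge1-23/K$.

**P4:** With probability $1-O(1/K)$, we have $2r_i\le L_i\le8K^2r_i$ for all $i$.

### 5.2. Proposed edges

Let $U_i\sim\text{Poisson}(10K^2r_i)$, independently of each other and of everything else. The entries $h_{i,s}$ with $s\le U_i$ are *active*, and such an entry *proposes* the pair $\{i,v(h_{i,s})\}$. Let $R$ be the simple graph of proposed pairs, with loops discarded. By Poisson thinning,
$$R\sim B\big(1-\exp\{-20K^2r_ir_j/N\}\big).$$
If $L_i\le U_i$ for all $i$, then every edge created by Algorithm 1 belongs to $R$.

### 5.3. Surviving edges

Some pairs of $\mu_0$ are never deleted, and these must be covered as well. Which pairs survive depends on the whole run in a complicated way. However, we can identify most of the deleted pairs without following the run.

Call an active entry $h_{i,s}$ with $s\le2r_i$ *safe* if $j=v(h_{i,s})$ satisfies $j\neq i$ and $ij\notin F\cup\bar\mu_0$, and no other active entry proposes $ij$. A half-edge is *marked* if it is the value of a safe entry.

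Let $A$ be the set of pairs of $\mu_0$ that project into $R$. Let $\mathcal F$ be the $\sigma$-field generated by the stacks, the $U_i$ and $A$. The marks are $\mathcal F$-measurable, because $A$ tells us which proposed pairs lie in $\bar\mu_0$. So is the event $E$ that

- $U_i\ge8K^2r_i$ and $\deg_R(i)\le D$ for all $i$;
- $|A|\le N/20$;
- at most $N/5$ half-edges are unmarked.

**P5:** $\mathrm P(E)=1-O(1/K)$.

**P6:** On an extension of the probability space, there is a graph $R'\sim B(1-\exp\{-5r_ir_j/N\})$, independent of $\mathcal F$, with the following property. On $E$, every pair of $\mu_0$ consisting of two unmarked half-edges projects into $R\cup R'$.

**P7:** A uniform $H\in\mathcal G(r,F)$ can be coupled with $B(1-\exp\{-25K^2r_ir_j/N\})$ so that it is contained in this graph with probability $1-O(1/K)$.

Property P6 is the central step. A pair joining two unmarked half-edges can always be exchanged with one of the many pairs joining two marked half-edges. Its conditional probability thus stays of order $1/N$, however many of the other unmarked pairs have been examined. This removes the difficulty with the last edges.

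## 6. Results

### 6.1. Proof of Theorem 1

Construct $F=G_{1-\eta}$, $B^-$ and $B^+$ as in P2, and let $r=r(1-\eta)$. We draw $H$ uniformly from $\mathcal G(r,F)$, conditionally on everything constructed so far. Then $G=F\cup H$ has the law of $G(d)$.

Suppose that (4.1) holds. We check (5.1) with $D=\Delta$. Clearly $\deg_F(i)\le\Delta$. Also
$$r_i\ge(1-\eta)\eta\delta\ge K\log n\qquad\text{and}\qquad K^3r_i\le2K^3\eta\Delta\le\Delta .$$
A set $S$ of at most $4\Delta$ nodes has $d(S)\le4J$, so $r(S)/N\le5J/M\le K^{-3}$. Moreover, $r_ir_j/N\le2\eta\lambda_{ij}$.

By P7, and after adding independent edges, we can draw $H$ together with
$$B^*\sim B(q),\qquad q_{ij}=1-\exp\{-50K^{-2}\lambda_{ij}\},$$
so that $H\subseteq B^*$ with conditional probability $1-O(1/K)$. If (4.1) fails, draw $H$ and $B^*\sim B(q)$ independently. The conditional law of $B^*$ is the same in every case, so $B^*$ is independent of $B^+$.

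It follows that $B^+\cup B^*$ has independent edges. Since $(1-p_{ij})\lambda_{ij}=p_{ij}$, its edge probabilities are at most
$$(1+\gamma)p_{ij}+(1-p_{ij})q_{ij}\le(1+\gamma+50K^{-2})p_{ij}\le(1+1/K)p_{ij}.$$
With probability $1-O(1/K)$, we have $B^-\subseteq G\subseteq B^+\cup B^*$. Deleting edges independently from $B^-$ and adding edges independently to $B^+\cup B^*$ gives $G^-$ and $G^+$. ∎

### 6.2. Application to tests with fixed degrees

Let $T$ be a statistic that cannot decrease when an edge is added, such as a subgraph count, a scan statistic or the largest adjacency eigenvalue. Theorem 1 gives
$$\mathrm P\{T(G^-)\ge t\}-C/K\ \le\ \mathrm P\{T(G(d))\ge t\}\ \le\ \mathrm P\{T(G^+)\ge t\}+C/K,$$
simultaneously for all such $T$ and all $t$. Up to the error $C/K$, the $p$-value under the fixed-degree null is bracketed by two $p$-values computed with independent edges.

### 6.3. Comparison of degree sequences

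Suppose that $d$ and $d'$ both satisfy $\delta\gg\log n$ and $\Delta^2=o(M)$. Suppose also that their connectivities satisfy $\pi_i'\ge(1+\varepsilon)\pi_i$ for all $i$ and a fixed $\varepsilon>0$. For large $n$, the upper graph for $d$ has smaller edge probabilities than the lower graph for $d'$. Joining the couplings gives $G(d)\subseteq G(d')$ with probability $1-o(1)$.

## 7. Conclusion

We have shown that the multiplicative model approximates the uniform graph with specified degrees from both sides, whenever $\delta\gg\log n$ and $J=o(M)$. The proof uses neither enumeration formulas nor mixing-time bounds. The sampler starts at stationarity, so we only need to know where its edges come from. We have not optimized the powers of $K$. Dense irregular sequences are not covered, and would require the general $\beta$-model in place of the explicit connectivities $d_i/\sqrt M$. The analogous question for hypergraphs appears to need a different sampler.

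## Supplement

### S1. Derivations

We take $K_0$ sufficiently large. We use Chernoff's bounds for binomial and Poisson variables. We also use the standard fact that indicators whose conditional probabilities, given the past, are at most $q$ can be coupled below independent Bernoulli$(q)$ variables, and similarly for lower bounds. Since $r_i\ge K\log n$ in Section 5, a failure probability $\exp\{-\Omega(r_i)\}$ at each node sums to $O(1/K)$.

**Proof of P1.** Put $\beta=\xi N$. Let $\mathcal G_+$ and $\mathcal G_-$ consist of the members of $\mathcal G(r,F)$ that contain and omit $uv$, respectively.

For $H\in\mathcal G_+$, choose an ordered edge $(x,y)$ of $H$ with $x\notin\Gamma_{H\cup F}[u]$ and $y\notin\Gamma_{H\cup F}[v]$. There are at least $N-2\beta$ choices. Replacing $uv,xy$ by $ux,vy$ gives a member of $\mathcal G_-$, and each member arises at most $r_ur_v$ times. Hence
$$\mathrm P(uv\in H)\le\frac{|\mathcal G_+|}{|\mathcal G_-|}\le\frac{r_ur_v}{N-2\beta}. \tag{S1}$$
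This gives the upper bound and shows that $\mathcal G_-\ne\emptyset$. The argument used only that $\beta<N/2$ bounds the weights of the neighbourhoods.

Now let $H$ be uniform on $\mathcal G_-$. Choose a neighbour $x$ of $u$ and a neighbour $y$ of $v$ in $H$. If $y\notin\Gamma_{H\cup F}[x]$, then replacing $ux,vy$ by $uv,xy$ gives a member of $\mathcal G_+$. Each member arises at most $N$ times.

To count the excluded choices, reveal the edges at $u$ and fix $x$. After the edges at one or two nodes are revealed, the remaining edges are uniform on some $\mathcal G(r',F)$. Here $r'\le r$, $r'(V)\ge N-4\beta$, and the neighbourhood bound $\beta$ still holds. By (S1),
$$\mathrm P(vx\in H\mid\text{edges at }u)\le \frac{r_vr_x}{N-6\beta}\le\frac{r_v\beta}{N-6\beta}.$$
Next, reveal the edges at $x$. Applying (S1) to each $y\in\Gamma_{H\cup F}[x]\setminus\{x,u,v\}$ shows that the expected number of these nodes adjacent to $v$ is also at most $r_v\beta/(N-6\beta)$. The nodes $u$ and $v$ cannot occur as $y$.

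The expected number of excluded pairs $(x,y)$ is therefore at most $2r_ur_v\xi/(1-6\xi)\le4\xi r_ur_v$. Thus $N|\mathcal G_+|\ge(1-4\xi)r_ur_v|\mathcal G_-|$. ∎

**Proof of P2.** The Dvoretzky–Kiefer–Wolfowitz inequality (Massart, 1990) states that the empirical distribution function of $m$ independent observations deviates from the true one by more than $z$ with probability at most $2e^{-2mz^2}$. Apply it to the $d_i$ labels at each node $i$. With probability at least $1-2n\exp(-2\eta^4\delta)\ge1-1/K$,
$$|r_i(t)-(1-t)d_i|\le\eta^2d_i\le\eta(1-t)d_i\qquad\text{for all } i \text{ and all } t\le1-\eta. \tag{S2}$$

The process $(G_t)$ is Markov. It adds a missing edge $ij$ at rate
$$\rho_{ij}(t)=\frac{\mathrm P(ij\in G\mid G_t)}{1-t}.$$
For $H\in\mathcal G(r(t),G_t)$, the graph $H\cup G_t$ has degrees $d$, so each of its closed neighbourhoods has $d$-weight at most $2J$. Whenever the inequalities in (S2) hold at time $t$, P1 therefore applies with $\xi=3K^{-4}$. The conditional odds of $ij$ are then $\{1+O(K^{-4})\}(1-t)\lambda_{ij}$, and so
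$$(1-\gamma)\rho^*_{ij}(t)\le\rho_{ij}(t)\le(1+\gamma)\rho^*_{ij}(t),\qquad \rho^*_{ij}(t)=\frac{\lambda_{ij}}{1+(1-t)\lambda_{ij}}.$$

Realize the process on $[0,1-\eta]$ using independent unit-rate Poisson processes $\Pi_{ij}$ on $[0,1-\eta]\times[0,\infty)$. A missing edge $ij$ is added at time $t$ if $\Pi_{ij}$ has a point $(t,y)$ with $y\le\rho_{ij}(t-)$. Let $B^{\pm}$ contain $ij$ if $\Pi_{ij}$ has a point below the deterministic curve $(1\pm\gamma)\rho^*_{ij}$. Each of $B^\pm$ has independent edges, and (S2) implies (4.1).

Finally,
$$\exp\Big\{-\int_0^{1-\eta}\rho^*_{ij}(t)\,dt\Big\}=\frac{1+\eta\lambda_{ij}}{1+\lambda_{ij}}=1-(1-\eta)p_{ij}.$$
The edge probabilities of $B^\pm$ are thus $1-\{1-(1-\eta)p_{ij}\}^{1\pm\gamma}$. Bernoulli's inequality gives the stated bounds. ∎

**Proof of P3.** Run the chain indefinitely on $\Omega=\Omega_0\cup\Omega_2$. Every possible transition between distinct states has probability $1/N$, and we check that it can be reversed.

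Opening a pair and closing it are mutually inverse. Suppose instead that a move replaces $\{h,h'\}$ by $\{a,h\}$. Since $h$ was not blocked, $v(h')\ne v(a)$. The new projection therefore does not contain $v(h)v(h')$, and this pair is neither a loop nor in $F$. So $h$ is not blocked for the new head $h'$, and picking it reverses the move. The transition matrix is symmetric, and the uniform distribution on each communicating class is stationary.

We use the following facts about a finite irreducible chain with stationary law $\varpi$, started from $\varpi(\cdot\mid S)$. Its state at the first return to $S$ again has law $\varpi(\cdot\mid S)$, and the mean return time is $1/\varpi(S)$ (Kac, 1947). Applying these to each class shows that $\mu_\tau$ is uniform on $\Omega_0$ and that $\mathrm E\tau\le K|\Omega|/|\Omega_0|$.

To bound $|\Omega_2|$, fix $a$ and $b$. Given $(\nu,a,b)\in\Omega_2$, choose an ordered pair $(x,y)$ of $\nu$ with $v(x)\notin\Gamma_{\bar\nu\cup F}[v(a)]$ and $v(y)\notin\Gamma_{\bar\nu\cup F}[v(b)]$. There are at least $N-2-2\xi N\ge N/2$ choices. Replace $\{x,y\}$ by $\{a,x\}$ and $\{b,y\}$.

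The two new pairs have different projections. Equality would require either $v(x)=v(y)$, or $v(y)=v(a)$, and the latter makes $v(x)$ adjacent to $v(a)$. The result thus lies in $\Omega_0$, and it determines $\nu$, $x$ and $y$. Summing over $a$ and $b$ gives $|\Omega_2|\le2N|\Omega_0|$. Hence $\mathrm E\tau\le3KN$, and $\mathrm P(\tau>K^2N)\le3/K$.

Each step enters $\Omega_0$ with conditional probability at most $1/N$. The expected number of returns in $20N$ steps is at most $20$, so $\mathrm P(\tau\le20N)\le20/K$. ∎

**Proof of P4.** For the lower bound, we claim that from any state, the head lies in $X_i$ two steps later with probability at least $r_i/(2N)$.

Let $\nu$ be the current matching. Let $z\in X_i$ be matched, with partner $y$. Suppose that the first pick $h$ is matched and not blocked, and that $h'=\nu(h)$ satisfies $v(h')\notin\Gamma_{\bar\nu\cup F}[v(y)]$. At most $2+2\xi N$ picks fail these conditions.

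After this step, the head is $h'$ and $y$ is still matched to $z$. Any newly created edge avoids $v(h')$, so $y$ is not blocked. Picking $y$ next moves the head to $z$. Summing over at least $r_i-2$ choices of $z$ gives probability at least $(r_i-2)(1-2\xi-2/N)/N\ge r_i/(2N)$, as claimed.

The number of times among $2,4,\dots,20N-2$ at which the head lies in $X_i$ therefore dominates a Binomial$(9N,r_i/(2N))$ variable. It is at least $2r_i$, except with probability $e^{-r_i/2}$. If $\tau>20N$, each of these times is followed by a use of stack $i$ before the algorithm stops.

For the upper bound, call a step an *arrival at $i$* if it changes the state and the new head lies in $X_i$. This requires picking the partner of an element of $X_i$, which has conditional probability at most $r_i/N$. Except with probability $e^{-K^2r_i/3}$, there are at most $2K^2r_i$ arrivals in the first $K^2N$ steps.

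Each unblocked use of stack $i$ changes the state, so it is preceded by its own arrival at $i$. Each use is unblocked with conditional probability at least $1-\xi\ge1/2$. The probability that stack $i$ is used $8K^2r_i$ times, with at most $2K^2r_i$ of these uses unblocked, is at most $e^{-K^2r_i/2}$. Combining these bounds with P3 and summing over $i$ proves the claim. ∎

**Proof of P5.** The number of active entries that belong to stack $i$ or take a value in $X_i$ is Poisson with mean at most $20K^2r_i$. Let $E_0$ be the event that, for every $i$, this number is at most $D$ and $U_i\ge8K^2r_i$. Since $D\ge K^3r_i$, we have $\mathrm P(E_0)=1-O(1/K)$. The first condition in $E$ holds on $E_0$.

As $R$ is independent of $\mu_0$,
$$\mathrm E(|A|\mid\mu_0)\le\sum_{ij\in\bar\mu_0}\frac{20K^2r_ir_j}{N}\le10K^2\xi N=\frac{10N}{K}.$$
Thus $\mathrm P(|A|>N/20)\le200/K$.

The entries $h_{i,s}$ with $s\le2r_i$ are $2N$ independent uniform picks. They miss at most $e^{-2}N<0.136N$ half-edges on average. Changing one pick changes this count by at most one. By the bounded differences inequality, they miss at most $0.15N$ half-edges, except with probability $e^{-\Omega(N)}$.

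Fix one of these entries, in stack $i$, and condition on $\mu_0$, all the $U_j$ and all other entries. Let $S$ consist of $\Gamma_{F\cup\bar\mu_0}[i]$ and the nodes joined to $i$ by the proposals of other active entries. The set $S$ does not depend on the value of our entry. On $E_0$, we have $|S|\le4D$, and the entry is unsafe only if its node lies in $S$. By (5.1), the probability that $E_0$ holds and the entry is unsafe is at most $\xi$.

By Markov's inequality, at most $N/20$ of the $2N$ entries are unsafe, except with probability $O(1/K)$. Altogether, at most $0.15N+0.05N=N/5$ half-edges are unmarked. ∎

**Proof of P6.** Condition on $\mathcal F$ and suppose that $E$ holds. Then $\mu_0$ is uniform among the members of $\Omega_0$ whose pairs projecting into $R$ are exactly those in $A$.

List all pairs $\{x,y\}$ of unmarked half-edges with $v(x)\neq v(y)$ and $v(x)v(y)\notin R$. Reveal, one at a time, whether each belongs to $\mu_0$. We claim that every conditional probability is at most $4/N$.

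Let $\{x,y\}$ be the next pair, and let $\mu$ be a matching that contains it and agrees with all the information so far. Choose an ordered pair $(x',y')$ of $\mu$ such that both half-edges are marked, $\{x',y'\}\notin A$, and
$$v(x')\notin\Gamma_{\bar\mu\cup F\cup R}[v(x)],\qquad v(y')\notin\Gamma_{\bar\mu\cup F\cup R}[v(y)].$$
Each of these neighbourhoods has at most $4D$ nodes. The number of choices is therefore at least
$$N-\frac{2N}{5}-2|A|-2\xi N\ge\frac N4 .$$

Replace $\{x,y\},\{x',y'\}$ by $\{x,x'\},\{y,y'\}$. The new pairs have different projections, because $v(x')\ne v(y)$ and $v(x)\neq v(y)$. The resulting matching is thus admissible. None of the four pairs projects into $R$, so $A$ is unchanged. The three pairs other than $\{x,y\}$ each contain a marked half-edge, so they are not on the list.

The new matching therefore agrees with all the information so far and omits $\{x,y\}$. It determines $x'$ and $y'$ as the partners of $x$ and $y$, and hence determines $\mu$. This proves the claim.

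Since $4/N\le1-e^{-5/N}$, the listed pairs that belong to $\mu_0$ can be included in a random set that contains each listed pair independently with probability $1-e^{-5/N}$. Include each unlisted pair of half-edges independently with the same probability. Outside $E$, do this for all pairs. The conditional law of the resulting set does not depend on $\mathcal F$. Its projection, with loops discarded and repeated edges merged, is the required graph $R'$. ∎

**Proof of P7.** By P3, the output $H$ is uniform. By P4 and P5, with probability $1-O(1/K)$, the event $E$ holds and $2r_i\le L_i\le U_i$ for all $i$. Assume this.

Every edge created by the algorithm lies in $R$. Every safe entry $h=h_{i,s}$ is used. When it is used, the pair $\{i,v(h)\}$ is not a loop, does not lie in $F\cup\bar\mu_0$, and has not been created earlier, since no other active entry proposes it. So $h$ is not blocked, and the pair of $\mu_0$ containing $h$ is deleted at this step unless it was deleted earlier.

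Consequently, each pair of $\mu_\tau$ either was created by the algorithm, or is a pair of $\mu_0$ with two unmarked half-edges. By P6, $H\subseteq R\cup R'$. The graphs $R$ and $R'$ are independent, so
$$R\cup R'\sim B\big(1-\exp\{-(20K^2+5)r_ir_j/N\}\big).$$
Adding independent edges gives the stated coupling. ∎
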